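\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\e}{\epsilon}
\renewcommand{\d}{\delta}
\renewcommand{\L}{{\cal L}}
\newcommand{\B}{{\cal B}}
\newcommand{\D}{{\cal D}}
\newcommand{\Hs}{{\cal H}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\pf}{\underline{Proof} }

\begin{document}

\title{Sharp multiplier estimates for hypersurfaces\\ with flat directions and mixed signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate Fourier multipliers adapted to the sector decomposition of a
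hypersurface with flat directions and curvatures of both signs. For quadratic
cones of every signature the estimate is sharp for all $p$, up to $\d^{-\e}$.
It gives the optimal Bochner--Riesz index on nondegenerate conical surfaces in
$\R^{d+1}$ for $p\geq2+\frac8{3d-5}$, whereas decoupling stops at
$2+\frac4{d-1}$, and on $k$-cones for all $p$.
\end{abstract}

This article concerns the multiplier problem that motivated Wolff's inequality,
at exponents where that inequality no longer holds.

Let $S$ be a compact piece of a smooth hypersurface in $\R^{d+1}$ which has at
every point $\ell$ positive, $j$ negative and $k$ vanishing principal curvatures.
We orient it so that $\ell\geq j$, and assume that $m:=\ell+j=d-k\geq1$. Such a
surface is ruled by $k$-planes, along which the normal is constant. The classes
considered by {\L}aba and Pramanik \cite{LP} are all of this type: they are the
nondegenerate surfaces ($k=0$), the conical surfaces over these ($k=1$), and the
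$k$-cones (for which $j=0$).

Let $T_\alpha$ have the multiplier $\operatorname{dist}(\cdot,S)^\alpha\chi$,
where $\chi$ is a smooth cutoff supported close to $S$ and away from its boundary.
We always write
\[ s=\Big|\frac12-\frac1p\Big|. \]
For $\alpha>0$, one expects $T_\alpha$ to be bounded on $L^p$ when
\begin{equation}\label{index}
\alpha>(m+1)s-\tfrac12,
\end{equation}
and this threshold cannot be lowered. Building on \cite{Wo}, \cite{LW}, the paper
\cite{LP} proved the bound for large $p$ and suitably small $k$, by means of an
$\ell^p$ decoupling inequality. The sharp decoupling theorems of Bourgain--Demeter
\cite{BD1}, \cite{BD2} and Guo--Oh \cite{GO} give it for $p\geq2+4/m$ in the
three classes above. That is the limit of the method.

Decoupling applies to a larger class of multipliers, which we now define. For
$a\in S$, the {\em $\d$-sector} $\Pi_a$ is a box centered at $a$, of size about
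$\d$ in the normal direction, $1$ along the ruling, and $\d^{1/2}$ in the other
$m$ directions. A {\em $\d$-symbol} is a sum $M=\sum_aM_a$ over a finitely
overlapping family of sectors, where each $M_a$ is supported in $\Pi_a$ and in the
$\d$-neighbourhood of $S$, and has uniformly bounded derivatives of each order
once $\Pi_a$ is rescaled to a unit cube. A partition of unity by sectors, with an
arbitrary sign on each piece, is the basic example. Put
\[ \nu=0\ \hbox{ if }j=0,\qquad \nu=j+k\ \hbox{ if }j\geq1. \]

\begin{theorem}\label{thm1}
Assume that $\nu\leq m$. Then for every $\d$-symbol $M$, $1\leq p\leq\infty$ and
$\e>0$,
\begin{equation}\label{main}
\|M(D)f\|_p\leq C_\e\,\d^{-\max\{\frac\nu2s,\ (m+1)s-\frac12\}-\e}\|f\|_p .
\end{equation}
\end{theorem}

The condition $\nu\leq m$ holds for all the surfaces of \cite{LP}. The two
exponents in \eqref{main} agree at
\[ p_0=2+\frac4{2m-\nu}. \]

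\begin{theorem}\label{thm2}
The exponent in \eqref{main} is optimal for every $p$ in each of the following
cases:

(i) $j=0$;

(ii) $S$ is a piece of a hyperbolic paraboloid of any signature;

(iii) $S$ is a piece of a cone $\{\langle Ax,x\rangle=0\}$, where $A$ is an
invertible indefinite symmetric matrix.

\noindent Moreover, whenever $k\leq j\leq\ell$ there is a surface of type
$(\ell,j,k)$ for which it is optimal for every $p$.
\end{theorem}

Thus flat directions cost nothing on a convex surface, but they change the answer
once curvatures of both signs are present. The multiplier of $T_\alpha$ is a
dyadic sum of terms $\d^\alpha M_\d$, with $M_\d$ a $\d$-symbol, so we obtain:

\begin{corollary}\label{cor}
If $\nu\leq m$ and $\max(p,p')\geq p_0$, then $T_\alpha$ is bounded on $L^p$ in
the sharp range \eqref{index}. If $j=0$, and in particular for $k$-cones, this
holds for all $p$, provided that $\alpha>0$.
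\end{corollary}

For conical surfaces $p_0\leq2+\frac8{3d-5}$, which is below the decoupling
exponent for all $d\geq4$. For the round cone, the full range comes from the local
smoothing theorems of Guth--Wang--Zhang \cite{GWZ} ($d=2$) and OpenAI \cite{OA}
(all $d$); see also \cite{Wa}, \cite{Te}. Those proofs use the definiteness of the
curvature. For $k=0$ and mixed signature, the exponent
$p_0=2+\frac8{4m-2j}$ may be compared with the exponents $2+\frac8{3m-2j}$ ($m$
even) and $2+\frac8{3m-2j+1}$ ($m$ odd) obtained by Hickman--Iliopoulou \cite{HI}
for general oscillatory integrals. See \cite{BHR} for later work on such
operators, and \cite{DW} for restriction to the hyperbolic paraboloid in $\R^3$
below our $p_0$.

When $j\geq1$, we do not determine the sharp index of $T_\alpha$ for $2<p<p_0$. By
Theorem \ref{thm2}, for quadratic cones this range is out of reach of any argument
that is insensitive to changes of sign on the sectors.

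We prove Theorem \ref{thm1} through a weighted $L^2$ inequality. Two ingredients
are adapted from \cite{OA}, as explained in \cite{Wa}. One is a quaternionic
Monge--Amp\`ere equation with a degenerate background, together with radial
comparisons in an auxiliary variable. The other is a positive conserved tensor
built from a wave. We use them separately. The equation is solved for the weight,
and produces a majorant that is superharmonic along quaternionic lines; this step
ignores the signature. The tensor is positive, with a decaying Gaussian factor,
only in the $\ell$ positive directions, and we use it there after approximating
$S$ by paraboloids in the manner of \cite{PS}.

In the $j$ negative directions we use only orthogonality. This requires the weight
to be thickened at each scale, which appears to cost a power of $\d$. The main new
point is that there is no additional cost at $p_0$. A plurisuperharmonic weight
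that spreads along a ray must spread sideways at the same time, so the loss already
allowed for focusing also pays for the thickening. Lemma \ref{product}, a relative
of Kiselman's minimum principle \cite{Ki}, makes this precise.

\section{Notation and preliminaries}

\noindent{\bf General notation:}
\medskip

$n=d+1$, \ $R=\d^{-1}$, \ $\sigma=\frac\nu{m+1}$, \ $\gamma=\frac2{2-\sigma}$.
Thus $(p_0/2)'=\frac{m+1}\gamma$.

$\e$: a small fixed number. We assume that $R$ is large in terms of $\e$.

$K$: a perfect square with $K\approx R^\e$. Also $E=K^\e$, $\rho=KE$, $L=K^8$.

$A\lesssim B$: $A\leq CB$, where $C$ may depend on $\e$. Exponents $C$, as in
$K^C$ or $E^C$, do not depend on $\e$.

$A\lessapprox B$: $A\leq C_\eta R^\eta B$ for all $\eta>0$.

$\negl$: a {\em negligible} quantity, that is, $O(R^{-N})$ for all $N$.

A {\em weight} is a nonnegative Borel function on $\R^n$. We set
\[ w_\sharp(X)=\sup_{|Y|_\infty\leq L}w(X+Y),\qquad\|w\|_\sharp=\|w_\sharp\|_{m+1}. \]
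Replacing $L$ by a constant multiple gives an equivalent norm.

\medskip\noindent{\bf Coordinates:}
\medskip

At a cost of $K^C$, we may assume that $M$ is smoothly cut off to a ball of radius
$1/K$ centered on $S$. After a rigid motion this ball is centered at $0$, and $S$
consists there of the points $(-\phi(\xi,\eta),\xi,\eta)$, where
$\xi=(\xi',\xi'')\in\R^\ell\times\R^j$ and $\eta\in\R^k$. We arrange that
$\nabla\phi(0)=0$ and that $D^2\phi(0)$ is diagonal, positive in $\xi'$ and zero
in $\eta$. The dual variables are $X=(t,x,y)$, $x=(x',x'')$.

By the rank theorem, $\nabla_\eta\phi=h(\nabla_\xi\phi)$ for a smooth $h$. The
normals to $S$ are therefore the vectors $\hat v=(1,v,h(v))$. Let
$\phi_0=\phi(\cdot,0)$. On the ruling through $(\xi,\eta)=(\omega,0)$ we have, with
$v=\nabla\phi_0(\omega)$,
\[ \xi=\omega-h'(v)^T\eta,\qquad \phi=\phi_0(\omega)+v\cdot(\xi-\omega)+h(v)\cdot\eta . \]
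If ${\bf p}$ is a point of this ruling with $|\eta|\lesssim1/K$, and
$v_0=\nabla\phi_0(\omega_0)$, it follows that
\begin{equation}\label{freq}
\begin{split}
{\bf p}\cdot\hat v_0&=-\phi_0(\omega)+v_0\cdot\omega+O(|\omega-\omega_0|^2/K),\\
{\bf p}\cdot(0,x,h'(v_0)x)&=x\cdot\big(\omega+O(|\omega-\omega_0|/K)\big).
\end{split}
\end{equation}
From now on $h$ is replaced by its Taylor polynomial of degree
$\lceil2/\e\rceil$ at $0$. This changes \eqref{freq} by harmless terms $O(R^{-2})$.

\medskip\noindent{\bf Frames and plates:}
\medskip

A {\em frame} is a linear map
\[ \L(t,x)=Tt\,\hat v_0+T^{1/2}(0,Jx,h'(v_0)Jx), \]
where $K^6\leq T\leq R$, $|v_0|\lesssim1/K$, and $J$ is a real matrix with
$\|J^{\pm1}\|\lesssim1$.

Let $T_i=K^iT_0$, $0\leq i\leq N_0$, where $K^6\leq T_0<K^7$ and $T_{N_0}=R$. Then
$N_0\lesssim1/\e$, with an absolute constant. A {\em cap of level $i$} is a cube
of side $T_i^{-1/2}$ in $\omega$-space, taken from nested grids. For such a cap
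$\theta$, let $\L_\theta$ be the frame with $T=T_i$, $J=I$, and $v_0$ the value of
$\nabla\phi_0$ at the center. Define
\[ I_\theta w(X)=\inf\{w(X+\L_\theta(t,x)):\ |t|\leq1,\ |x'|\leq1,\ |x''|\leq K\}. \]
The plate in this definition is wider than usual in the negative directions.

Let $F=M(D)f$. Grouping the sectors by caps, we write $F=\sum_\theta F_\theta$ at
each level. The spectrum of $F_\theta$ lies within $O(1/R)$ of the rulings with
$\omega\in C\theta$.

\section{Proof of Theorem \ref{thm1}}

The kernel of $M(D)$ decays rapidly outside $B(0,R)$. We may therefore assume
that $f$ is supported in $B(0,R)$, and that $\|f\|_2=1$. The inductive step is the
following; it is proved in Sections \ref{sec-w}--\ref{sec-step}.

\begin{proposition}\label{step}
For every weight $w$ with $\|w\|_\sharp<\infty$ there is a weight $w^+$ with
$\|w^+\|_\sharp\lessapprox\|w\|_\sharp$ such that, for $0\leq i<N_0$,
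\[
\sum_\theta\int|F_\theta|^2(I_\theta w)^\gamma\lesssim E^CK^{\gamma-1}
\sum_{\theta^+}\int|F_{\theta^+}|^2(I_{\theta^+}w^+)^\gamma+\negl\cdot\|w\|_\sharp^\gamma .
\]
Here $\theta$ and $\theta^+$ run over the caps of levels $i$ and $i+1$.
\end{proposition}

The estimate \eqref{main} holds for $p=2$ by Plancherel's theorem, and for
$p=\infty$ because there are $O(\d^{-m/2})$ sectors. By interpolation and duality,
it suffices to prove that for $p=p_0$,
\begin{equation}\label{goal}
\|F\|_p^2\lesssim K^CR^{\gamma-1}\|f\|_p^2 .
\end{equation}
Define $w$ by $w^\gamma=|F|^{p-2}/\|F\|_p^{p-2}$. Then $\|w\|_{m+1}=1$, and
$\|w\|_\sharp\lesssim K^C$ since $F$ has bounded spectrum. Put $w_0=w_\sharp$ and
$w_{i+1}=w_i^+$. There are at most $K^C$ relevant caps of level $0$, and
$w\leq I_\theta w_0$ for each. Since $E^{N_0}\leq K^C$, Cauchy--Schwarz and
Proposition \ref{step} give
\begin{equation}\label{top}
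\|F\|_p^2=\int|F|^2w^\gamma\lesssim K^CR^{\gamma-1}\sum_\theta\int|F_\theta|^2(I_\theta w_{N_0})^\gamma+\negl,
\end{equation}
where $\theta$ now has level $N_0$.

Write $F_\theta=M_\theta(D)f$. The kernel of $M_\theta(D)$ is negligible outside
the $K^2$-neighbourhood of $\L_\theta(\{|t|,|x|\leq E\})$. Corollary \ref{dilate}
below provides a weight $w_\infty=(((w_{N_0})_\sharp)^*)_\sharp$, with
$\|w_\infty\|_{m+1}\lesssim K^C$, which has the following property. If
$|X|\leq R^2$ and $I_\theta w_{N_0}(X)\geq A$, then $w_\infty\geq A/E^2$ on the
translate by $X$ of that neighbourhood. At such $X$ we may replace $f$ by its
restriction to $\{w_\infty\geq A/E^2\}$, with a negligible change in
$F_\theta(X)$. As $\sum_\theta|M_\theta|^2\lesssim1$, the sum in \eqref{top} is,
up to a negligible error,
\[ \lesssim\sum_{A\ {\rm dyadic}}A^\gamma\int_{w_\infty\geq A/E^2}|f|^2
\lesssim E^C\int|f|^2w_\infty^\gamma\lesssim K^C\|f\|_p^2 . \]
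This proves \eqref{goal}. \qed

\section{Plurisuperharmonic weights}\label{sec-w}

For $a,b\in\C^N$, let $\Delta_{a,b}$ be the sum of the second derivatives on
$\R^N\times\C^N$ along the four vectors
\begin{equation}\label{four}
(\re b,a),\quad(\im b,ia),\quad(\re a,-b),\quad(\im a,-ib).
\end{equation}
If $N=1$, this is $|a|^2+|b|^2$ times the Laplacian of $\R^3$. A lower
semicontinuous function $V$ is {\em plurisuperharmonic}, or {\em psh}, if
$\Delta_{a,b}\psi(q)\leq0$ for all $a,b$ whenever a smooth $\psi$ touches $V$ from
below at $q$. Since the coefficients are constant, this implies that
$\Delta_{a,b}V\leq0$ as a distribution, so $V$ may be mollified. A smooth $V$ is
{\em strictly} psh if $\Delta_{a,b}V<0$ for $(a,b)\neq0$.

Summing $\Delta_{a,0}$ over a real basis, we see that a psh function is
superharmonic after any real linear change of variables, made simultaneously in
$\R^N$ and $\C^N$. We will use the weak Harnack inequality: on a fixed open set
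with compact closure in a connected domain, the average of a nonnegative
superharmonic function is at most a constant times its infimum.

We write $(\tau,P)\in\C\times\C^m$ for the complex variables paired with $(t,x)$,
and let
\[ \D=\{|t|,|x|,|P|<K^2,\ \tfrac12<|\tau|<K^2\}. \]

\begin{proposition}\label{weights}
Let $\|w\|_\sharp=1$. There is a weight $w^*\leq1$, with
$\|w^*\|_\sharp\lessapprox1$ and $w^*\geq R^{-3n}$ on $B(0,R^3)$, such that:

\smallskip
(a) $\avg_Iw\lessapprox\inf_Iw^*$ for every segment $I\subset B(0,R^3)$ of length
at most $R^2$ and direction $\hat v$, where $v\in\R^m$, $|v|\leq\frac12$.

\smallskip\noindent
Furthermore, for every frame $\L$ and every $|X_0|\leq R^2$ there is a smooth,
strictly psh function $0<V\leq2$ on $\D$ such that:

\smallskip
(b) if $1\leq|\tau|\leq2$, then
\[ V(t,x,\tau,P)\gtrapprox\avg_{\zeta\in\C,\,|\zeta|\leq1}
w\big(X_0+\L(t+\re\zeta,\ x+\re(\zeta P/\tau))\big); \]

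(c) if $\mu,x_1\in\R^m$, $|\mu|\lesssim1$, $|x_1|\leq K^2/2$, and $V\geq A$ on
\[ \{|t|\leq\rho,\ \rho\leq|\tau|\leq2\rho,\ |x-x_1-t\mu|\leq1,\ |P-\tau\mu|\leq1\}, \]
then $w^*(X_0+\L(t,x_1+t\mu))\gtrapprox A$ for $|t|\leq\rho$.
\end{proposition}

We extend $w\mapsto w^*$ by homogeneity. The proof needs two elementary lemmas.

\begin{lemma}\label{cyl}
Let $N\geq10$, and let $V\geq0$ be superharmonic on
$\{\frac13<|\tau|<4N,\ |\zeta|<6N\}\subset\C^2$. Consider the rings
$\{1\leq|\tau|\leq2,\ |\zeta|\leq N\}$ and $\{N\leq|\tau|\leq2N,\ |\zeta|\leq N\}$.
The average of $V$ over either ring is $\lesssim\log^2N$ times its infimum over
their union.
\end{lemma}

\pf For $\frac12\leq r\leq2$, the function
\[ G_r=\cos\frac{\re\zeta}{2N}\,\cos\frac{\im\zeta}{2N}\,\Big(1+\frac{|\tau|^2}{N^2}\Big)\log_+\frac{|\tau|}r, \]
extended by zero outside $|\re\zeta|,|\im\zeta|\leq\pi N$, is subharmonic for
$|\tau|<2N$. Let $A$ be the average of $V$ over
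$\{N\leq|\tau|\leq2N,\ |\zeta|\leq5N\}$. Then $V\gtrsim A$ on that set, and
comparison with $G_{1/2}$ gives $V\gtrsim A/\log N$ on the inner ring. Next, cut
$G_r$ off smoothly in $N\leq|\tau|\leq2N$ and test $\Delta V\leq0$ against it.
Since $\Delta G_r$ has a positive single layer on $|\tau|=r$, the average of $V$
over $\{|\tau|=r,\ |\zeta|\leq N\}$ is $\lesssim A\log N$. \qed

\begin{lemma}\label{flat}
Let $W(q,u)\geq0$ be smooth, for $q$ in an open subset of the unit ball and
$u\in[-1,1]^N$. Put
\[ V(q)=\min\Big(1,\ \min_u\Big[W(q,u)+2e^{-K/3}(2-|q|^2)\sum_l\cosh\frac{Ku_l}3\Big]\Big). \]
Then
\begin{equation}\label{sandwich}
\min\big(1,\min_uW(q,u)\big)\leq V(q)\leq\min_{|u|_\infty\leq1/2}W(q,u)+\negl .
\end{equation}
Let $e_1,\dots,e_4$ be fixed vectors in $q$-space. Suppose that at each $(q,u)$
there are vectors $f_i$ with $\sum|f_i|^2\leq K^{-2}\sum|e_i|^2$ and
$\sum D^2W[(e_i,f_i)]\leq0$. Then $\sum D^2\psi[e_i]\leq0$ wherever a smooth
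$\psi$ touches $V$ from below.
\end{lemma}

\pf The bounds \eqref{sandwich} are clear. Let $\psi$ touch $V$ from below at $q$.
If $V(q)=1$, then $\psi$ has a local maximum there. Otherwise the minimum in $u$ is
interior, because the added term $Z$ is at least $1$ on the boundary of the cube.
Then $W+Z-\psi$ has a local minimum, so
$\sum D^2\psi[e_i]\leq\sum D^2Z[(e_i,f_i)]$. Each term $(2-|q|^2)e^{\pm Ku_l/3}$
of $Z$ contributes at most
$(\frac29+\frac43-2)e^{\pm Ku_l/3}\sum|e_i|^2\leq0$. \qed

\bigskip
\underline{Proof of Proposition \ref{weights}.}
{\it Step 1: the equation.} Write points of ${\mathbb H}^n$ as
$q=z+(X+iX^\circ){\bf j}$, with $z=(\tau,P,z_y)\in\C^n$ and $X,X^\circ\in\R^n$. The
quaternionic Hessian $\Hs u$ is the hyperhermitian form whose value at
$a+b{\bf j}$ is the Laplacian of $u$ along the corresponding right quaternionic
line. Explicitly, it is the sum of the second derivatives along the vectors whose
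$(X+iX^\circ,z)$-components are
\begin{equation}\label{four2}
(b,a),\quad(-ib,ia),\quad(a,-b),\quad(-ia,-ib).
\end{equation}
Dropping $X^\circ$ gives \eqref{four}. If $u$ depends only on $z$, the value is
$4\partial\bar\partial u[a]+4\partial\bar\partial u[b]$. Let $\det$ be the Moore
determinant, which has degree $n$ and is monotone on nonnegative forms \cite{Al}.
We use two known facts about a bounded domain $\Omega$ with a smooth defining
function whose quaternionic Hessian is positive on $\overline\Omega$.

\begin{itemize}
\item (Zhu \cite{Zh}.) For smooth $f>0$ on $\overline\Omega$ and smooth boundary
data, the Dirichlet problem $\det\Hs u=f$ has a solution
$u\in C^\infty(\overline\Omega)$ with $\Hs u>0$.
\item (Comparison principle \cite{Al}, \cite{WZ}.) If $u,u_1$ are smooth on
$\overline\Omega$, $\Hs u,\Hs u_1\geq0$, and $u\geq u_1$ on $\partial\Omega$, then
$\int_{u<u_1}\det\Hs u_1\leq\int_{u<u_1}\det\Hs u$.
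\end{itemize}

Let $\Lambda=R^5$ and $\Omega=\{|q|^2/\Lambda^2+|4\tau|^{-2}<1\}$. Set
\[ H(\tau,P)=\tau h(P/\tau),\quad\Phi=z_y-H(\tau,P),\quad
\B=\{(\tau,P):1\leq|\tau|\leq2,\ |P|\leq2\}, \]
and ${\cal Z}=\{z:(\tau,P)\in\B,\ |\Phi|\leq1\}$. The map $\Phi$ is holomorphic for
$\tau\neq0$. Hence $\Hs|\Phi|^2$ is nonnegative of rank $k$, and it vanishes when
$a,b\in\ker d\Phi$. Near ${\cal Z}$ its nonzero eigenvalues are $\approx1$.

Choose a smooth $g_1(X)\geq\sup_{|Y|_\infty\leq4L}w(X+Y)$ with
$\|g_1\|_{m+1}\lesssim1$, and a bump function $g_2(z)$ equal to $1$ near
${\cal Z}$. Solve
\[ \det\Hs u=(g_1g_2)^{m+1}+\Lambda^{-3n}\hbox{ in }\Omega,\qquad u=|\Phi|^2\hbox{ on }\partial\Omega, \]
and let $W=|\Phi|^2-u$. Then
\begin{equation}\label{tang}
\Hs W(a+b{\bf j})\leq0\quad\hbox{for }a,b\in\ker d\Phi .
\end{equation}
Also $W\geq0$, since at an interior minimum we would have
$\Hs|\Phi|^2\geq\Hs u>0$. For $0<\kappa\leq2$ and $|X|\leq R^4$, let
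$W_\kappa(X,\tau,P)$ be the minimum of $W$ over the points
\[ \big(X+Y+iX^\circ,\ \tau,P,H(\tau,P)+c\big),\qquad
|Y|_\infty\leq\kappa L,\ \ |X^\circ|_\infty\leq\frac{\kappa\Lambda}{20n},\ \ |c|\leq1 . \]
Define $w^*(X)$ to be $\min_{\B}W_{1/16}(X,\cdot)$, truncated to the interval
$[R^{-3n},1]$, if $|X|\leq R^3$, and $0$ otherwise.

\smallskip
{\it Step 2: size.} We claim that
\begin{equation}\label{lower}
W_2(X,\tau,P)\gtrsim w_\sharp(X),\qquad(\tau,P)\in\B .
\end{equation}
Let $A=w_\sharp(X)$, so that $A\leq1$. Let $q_0$ be one of the points in the
definition of $W_2$. On a ball of small fixed radius $r$ about $q_0$ we have
$\det\Hs u\geq A^{m+1}$. Suppose that $W-c_0A(r^2-|q-q_0|^2)$ had a negative minimum
on this ball. It would be interior, and there
\[ \det\Hs u\leq\det(\Hs|\Phi|^2+8c_0AI)\lesssim(c_0A)^{m+1}. \]
This is impossible for small $c_0$, which proves \eqref{lower}.

Next let $0<A\leq1$, and apply the comparison principle with
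\[ u_1=|\Phi|^2-A+A\frac{\log(1+|z|^2)}{\log(1+\Lambda^2)} . \]
We have $\{W>A\}\subset\{u<u_1\}$, and $\det\Hs u_1\gtrapprox A^{m+1}$ for
$z\in{\cal Z}$. Therefore
$|\{W>A,\ z\in{\cal Z}\}|\lessapprox A^{-m-1}\Lambda^n$. For $A\geq R^{-3n}$, it
follows that the $L/16$-neighbourhood of $\{w^*>A\}$ has measure
$\lessapprox A^{-m-1}$. Summing over dyadic $A$ gives
$\|w^*\|_\sharp\lessapprox1$.

\smallskip
{\it Step 3: propagation.} Let $v\in\C^m$, $|v|\leq1$. By \eqref{tang}, $W$ is
superharmonic on each quaternionic line
$(\tau,\zeta)\mapsto(X+iX^\circ+\zeta\hat v,\ \tau\hat v+(0,0,c))$. For
$10\leq N\leq R^2$, Lemma \ref{cyl} gives
\begin{equation}\label{line}
\avg W_\kappa(X+\re(\zeta\hat v),\tau,\tau v)\lessapprox
\inf W_{\kappa/2}(X+\re(\zeta\hat v),\tau,\tau v),
\end{equation}
with the average over either ring and the infimum over both.

We also need to pass between different lines. Let $R^{-4n}\leq A\lesssim1$,
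$\frac18\leq\kappa\leq1$ and $|v_1|\leq\frac12$. We claim that
\begin{equation}\label{spread}
\begin{split}
&\hbox{if }W_\kappa(X,\tau,\tau v)\geq A\hbox{ for }1\leq|\tau|\leq2,\ |v-v_1|\leq R^{-3},\\
&\hbox{then }W_{\kappa/2}(X,\cdot)\gtrapprox A\hbox{ on }\B .
\end{split}
\end{equation}
Fix $\tau$ and $c$. Apply Lemma \ref{flat} with $q=P/10$, and with $(Y,X^\circ)$,
rescaled to the unit cube, as the variable $u$. Its hypothesis holds for
$(e_i)=(a,ia,0,0)$, by \eqref{tang} with $b=0$; the second derivatives of $H$
cancel because $H$ is holomorphic. We obtain a nonnegative function on $|P|<10$
which is plurisuperharmonic in the usual complex sense, and is $\gtrsim A$ on
$|P-\tau v_1|\leq R^{-3}$. Comparison with $\log(8/|P-\tau v_1|)$ on complex lines
shows that it is $\gtrsim A/\log R$ for $|P|\leq2$. Now use \eqref{sandwich}.

Part (a) follows by applying \eqref{lower}, then \eqref{line} with $N\approx1+|I|$
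for all complex directions within $R^{-3}$ of the given one, and then
\eqref{spread}. For $|I|\leq1$, \eqref{lower} alone suffices.

\smallskip
{\it Step 4: the local functions.} For $(t,x,\tau,P)$ in a neighbourhood of
$\overline\D$, evaluate $W$ at the point with $(X+iX^\circ)$-component
$X_0+\L(t,x)+Y+iX^\circ$ and with
\[ z=T\tau\hat v+(0,0,c),\qquad v=v_0+T^{-1/2}JP/\tau . \]
The map $(\tau,P)\mapsto z$ is holomorphic, with values in $\{\Phi=c\}$. Taylor's
formula for $h$ shows that its differential sends $a$ to $\L a+O(K^4|a|)$.

Given $a,b\in\C^{m+1}$, apply \eqref{tang} to their images under this differential.
The vectors \eqref{four2} are then lifts of the vectors \eqref{four}. Their
$Y$-components are $O(K^4(|a|+|b|))$, and their $X^\circ$-components are
$O(R(|a|+|b|))$. Once again the second derivatives of the parametrization cancel.
After we rescale $\D$ to the unit ball and $(Y,X^\circ)$ to the unit cube (with
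$\kappa=1$), Lemma \ref{flat} applies, because $L=K^8$.

Take the minimum over $|c|\leq1$, mollify at a very small scale, and add a
negligible positive concave quadratic. The result is a smooth, strictly psh
function $0<V\leq2$ with
\[ \min(1,W_1)\leq V\leq W_{1/2}+\negl, \]
where $W_\kappa$ is evaluated at $(X_0+\L(t,x),T\tau,T\tau v)$.

Since $\re(T\zeta\hat v)=\L(\re\zeta,\re(\zeta P/\tau))+O(K^4)$ for $|\zeta|\leq1$,
part (b) follows from \eqref{lower} and \eqref{line} with $N=T$.

In (c) we may assume that $A\geq R^{-3n}$. Let $v_1=v_0+T^{-1/2}J\mu$,
$X=X_0+\L(0,x_1)$ and $N=\rho T$. For $|v-v_1|\leq R^{-3}$, the hypothesis gives
$W_{1/4}(X+\re(\zeta\hat v),\tau,\tau v)\geq A/2$ on the outer ring. The same holds
if $X$ is shifted by $O(K^2)$. Now \eqref{line} and \eqref{spread} give the
conclusion, as $\L(t,t\mu)=Tt\hat v_1+O(\rho)$ for $|t|\leq\rho$. \qed

\begin{corollary}\label{dilate}
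Let $\L$ be a frame, $|X_0|\leq R^2$ and $r\geq1$. Let
$B\subset\{|t|,|x|\leq K^2\}$ be an axis-parallel box with sides $\gtrsim1$. If
$w\geq A$ on the $K^7$-neighbourhood of $X_0+\L(B)$, then
$w^*(X_0+\L(t,x))\gtrapprox A/r$ for all $(t,x)\in rB$ with $|t|,|x|\leq K^2$.
\end{corollary}

\pf Join $(t,x)$ to a point of $\frac12B$ whose first coordinate differs from $t$
by $\gtrsim1$. A fraction $\gtrsim1/r$ of this segment lies in $B$, and its slope
$\mu$ is $O(K^2)$. Its image under $X_0+\L$ stays within $O(K^6)$ of the segment
from $X_0+\L(t,x)$ in the direction $\hat v$, where $v=v_0+T^{-1/2}J\mu$. Apply
(a). \qed

\section{The negative directions}

In this section $j\geq1$, so that the subspace $\{t=0,\ x'=0\}$ has dimension
$\nu$. Define
\[ {\cal M}w(X)=\sup_I\Big(\avg_Iw^{1/\sigma}\Big)^\sigma, \]
where $I$ runs over the segments through $X$ of length at most $R^2$, possibly
zero, that are parallel to this subspace. The Nikodym maximal operator over tubes
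of width $1$ and length at most $R^2$ has norm $\lessapprox1$ on $L^\nu(\R^\nu)$.
This is elementary for $\nu=1$. For $\nu\geq2$ it follows from \cite{OA} and
\cite{Ta}, or from Proposition \ref{weights}(a) with $k=0$. Since
$(m+1)\sigma=\nu$, we obtain
\begin{equation}\label{Mbound}
\|{\cal M}w\|_\sharp\lessapprox\|w\|_\sharp .
\end{equation}
If $B$ is a disc parallel to the subspace and $r\geq1$, then clearly
\begin{equation}\label{Mdecay}
\inf_{rB}{\cal M}w\gtrsim r^{-\sigma}\inf_Bw .
\end{equation}

The next lemma eliminates the negative variables. We split
$P=(P',P'')$ as we did $x$, and write $q=(t,x',\tau,P')$ and $q''=(x'',P'')$. Let
$\D'$ be the set of $q$ with $|t|,|x'|,|P'|<K^2/2$ and $\frac12<|\tau|<K^2$. Put
$r_0=EK^{3/2}$.

\begin{lemma}\label{product}
Let $0<V\leq2$ be smooth and strictly psh on $\D$, and let $A>0$. There is a psh
function $0\leq U\leq2/A$ on $\D'$ such that:

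(i) if $U(q)>1$, then $V(q,q'')\geq A$ for $|x''|\leq r_0/2$, $|P''|\leq1$;

(ii) if $0\leq Y\leq KA$ and $V(q,q'')\geq Y\min(1,(K/|q''|)^\sigma)$ for
$|q''|\leq2r_0$, then
\[ Y^\gamma\lesssim E^CK^{\gamma-1}A^\gamma(1+U(q)). \]
\end{lemma}

\pf For $u\in\R\times\C$ let $\Theta(u)=r_0/|u|-1$, which is harmonic off the
origin. Let $U(q)$ be the least value of $\Theta(u)$ among those $0<|u|\leq r_0$
for which
\begin{equation}\label{adm}
V(q,\,q_1+eu)\leq A\Theta(u)
\end{equation}
holds with some unit vector $e\in\R^j$ and some $q_1\in\R^j\times\C^j$,
$|q_1|\leq1$. By compactness the minimum is attained and $U$ is lower
semicontinuous. Moreover $0<U\leq2/A$, because $0<V\leq2$.

Let $\psi$ touch $U$ from below at $q_0$, and let $(u_0,e,q_1)$ realize $U(q_0)$.
Put $G(q,u)=V(q,q_1+eu)-A\Theta(u)$. This function is strictly psh. Near
$(q_0,u_0)$ it is positive where $\Theta(u)<\psi(q)$, while $G(q_0,u_0)\leq0$.
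Since $d\Theta\neq0$, the point $(q_0,u_0)$ is a local minimum of $G$ on
$\{\psi-\Theta\geq0\}$. Hence there is $\lambda\geq0$ such that, at this point,
\[ dG=\lambda\,d(\psi-\Theta),\qquad D^2G\geq\lambda D^2(\psi-\Theta)\ \hbox{ on }\ker d(\psi-\Theta). \]

Fix $a,b\in\C^{1+\ell}$, not both zero. For $(\alpha,\beta)\in\C^2$, the values of
$d\Theta$ on the four vectors \eqref{four} built from $(\alpha,\beta)$ have squares
summing to $(|\alpha|^2+|\beta|^2)|\nabla\Theta|^2$. They therefore define a real
linear isomorphism $\C^2\to\R^4$. So we can choose $\alpha,\beta$ such that all
four vectors built from $(a,\alpha)$ and $(b,\beta)$ lie in $\ker d(\psi-\Theta)$.
Summing over them,
\[ 0>\Delta_{(a,\alpha),(b,\beta)}G\geq\lambda\Delta_{a,b}\psi . \]
Thus $\Delta_{a,b}\psi(q_0)<0$, and $U$ is psh.

If $U(q)>1$, then \eqref{adm} fails on $|u|=r_0/2$, where $\Theta=1$. Since
$V(q,q_1+eu)$ is superharmonic in $u$, it exceeds $A$ for $|u|\leq r_0/2$. This
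gives (i).

For (ii), put $Z=1+U(q)$ and $N=r_0/K=EK^{1/2}$. The minimizing $u$ has
$|u|=r_0/Z$, so \eqref{adm} yields $Y\min(1,(Z/N)^\sigma)\lesssim AZ$. If $Z\geq N$,
then $Y^\gamma\leq(KA)^{\gamma-1}Y\lesssim K^{\gamma-1}A^\gamma Z$. If $Z\leq N$,
then $Y^\gamma\lesssim A^\gamma N^{\sigma\gamma}Z^{(1-\sigma)\gamma}$. This
suffices, because
\[ \sigma\gamma=2(\gamma-1),\qquad(1-\sigma)\gamma\leq1 . \]
It is the first of these relations that determines $p_0$. \qed

\section{The positive directions}

In this section $x,P$ have $\ell$ components, and we omit the primes. A {\em
packet} is a function $f_\pi$ on $\R^\ell$ with $\|f_\pi\|_2\leq R^C$, labelled by
$\pi=(b_\pi,x_\pi)$ with $|b_\pi|\lesssim1$ and $|x_\pi|\lesssim\rho$. It has
spectrum in $B(b_\pi,CK^{-1/2})$, and it is negligible and rapidly decreasing
outside $B(x_\pi,EK^{1/2})$. We consider families in which each box of dimensions
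$K^{-1/2}\times K^{1/2}$ contains $O(1)$ labels. Let
\[ {\cal C}_\pi=\{|t|\leq2\rho,\ \rho\leq|\tau|\leq2\rho,\
|x-x_\pi-tb_\pi|\leq E^2K^{1/2},\ |P-\tau b_\pi|\leq E^2K^{1/2}\}. \]

\begin{lemma}\label{gauss}
Let $0\leq U\leq R^C$ be psh on $\D'$. Let $U_\flat(t_1,x_1)$ be its average over
$\{|t-t_1|,|x-x_1|,|P|\leq1,\ 1\leq|\tau|\leq2\}$. If
$u=e^{it\Delta/2}\sum_\pi f_\pi$, then
\[ \int_{|t|,|x|\leq\rho}|u|^2U_\flat\lesssim E^CK\sum_\pi\|f_\pi\|_2^2\,\inf_{{\cal C}_\pi}U+\negl . \]
\end{lemma}

\pf Let $g$ be the Fourier transform of $\sum f_\pi$, and set
\[ \mu(t,x,\tau,P)=|\tau|^{-\ell}\Big|\int e^{i(x\cdot\xi-t|\xi|^2/2)}e^{-|P-\tau\xi|^2/(2|\tau|)}g(\xi)\,d\xi\Big|^2 . \]
Let $\chi_0(x,P)$ be a smooth cutoff which equals $1$ for $|x|,|P|\leq K^2/8$ and
vanishes unless $|x|,|P|\leq K^2/4$. We first show that, up to a negligible error,
$\int U\mu\chi_0\,dx\,dP$ is superharmonic in $(t,\tau)$. The computation is that
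of \cite{OA} and \cite[Section 2.1]{Wa}, written for the Schr\"odinger equation.

Introduce a periodic dummy variable $x_*$, and let ${\bf x}=(t,x,x_*)$ and
${\bf p}=(-|\xi|^2/2,\xi,1)$. For $r=(r^0,r')\in\C^{1+\ell}$ put
$Q(r)=((r^0)^2,\,r^0r',\,-r'\cdot r'/2)$, and let $Q(\cdot,\cdot)$ be the associated
symmetric bilinear map. Then
\[ {\bf p}\cdot Q(r,\tilde r)=-\tfrac12(r'-r^0\xi)\cdot(\tilde r'-\tilde r^0\xi),
\qquad\hbox{so}\qquad{\bf p}\cdot Q(r,(1,\xi))=0 . \]
For $r_1,r_2\in\R^{1+\ell}$ define
\begin{gather*}
\Psi({\bf x},r_1,r_2)=\int(1,\xi)\,e^{i{\bf p}\cdot{\bf x}+{\bf p}\cdot Q(r_1)+{\bf p}\cdot Q(r_2)}g(\xi)\,d\xi,\\
Z_l=\overline\Psi\cdot\partial_{r_l}+2iQ(r_l,\overline\Psi)\cdot\partial_{\bf x},\qquad l=1,2 .
\end{gather*}
Differentiation gives $Z_l\Psi=0$, and the identity above gives
$\operatorname{div}Z_l=0$. The first order part of $Z_l\overline{Z_l}$ is
$-2iQ(\overline\Psi,\Psi)\cdot\partial_{\bf x}$, which is purely imaginary. Hence
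${\cal A}=\re\sum_lZ_l\overline{Z_l}$ is formally self-adjoint. At each point it is
the sum of the second derivatives along the four vectors $\re Z_l$, $\im Z_l$.

Put $r=r_1+ir_2$, and let $(\tau,P)$ be the first $1+\ell$ components of $Q(r)$.
Write $\Psi=\alpha+i\beta$ with $\alpha,\beta$ real. Let $a,b$ be the first
$1+\ell$ components of $2Q(r,\alpha)$ and $2Q(r,\beta)$. In the variables
$(t,x,\tau,P)$ the four vectors become exactly \eqref{four}. The second derivatives
of the change of variables cancel, since
$Q(\alpha)+Q(i\alpha)=Q(\beta)+Q(i\beta)=0$. Thus ${\cal A}$ acts on functions of
$(t,x,\tau,P)$ as $\Delta_{a,b}$. In particular ${\cal A}U\leq0$ (mollify $U$
first), and for $G=G(t,\tau)$ we have ${\cal A}G=4|\tau||\Psi^0|^2\Delta G$. The
Jacobian of $r\mapsto(\tau,P)$ is $4|\tau|^{1+\ell}$, and
$|\Psi^0|^2=|\tau|^\ell\mu$. For $G\geq0$ we conclude that
\begin{equation}\label{green}
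\int U\mu\chi_0\,\Delta G\,dt\,dx\,d\tau\,dP\leq\negl .
\end{equation}
This holds provided that $G$ is supported in $\{|t|\leq2\rho,\ 1\leq|\tau|\leq2\rho\}$
and has polynomially bounded Lipschitz norm, since $\Psi$ is then negligible
wherever $\chi_0$ is differentiated.

Take $G=\cos(t/\rho)(1+|\tau|^2/\rho^2)\log_+|\tau|$ for $|t|\leq\pi\rho/2$,
extended by zero and cut off smoothly in $\rho\leq|\tau|\leq2\rho$. For
$|\tau|<\rho$, the measure $\Delta G$ is nonnegative and dominates $\cos(t/\rho)$
times surface measure on $\{|\tau|=1,\ |t|\leq\rho\}$. So \eqref{green} gives
\begin{equation}\label{inout}
\int_{|t|\leq\rho,\ |\tau|=1}U\mu\chi_0\lesssim
\frac{\log\rho}{\rho^2}\int_{|t|\leq2\rho,\ \rho\leq|\tau|\leq2\rho}U\mu\chi_0+\negl .
\end{equation}

If $|\tau|=1$ and $|P|\leq1$, the Gaussian multiplier can be inverted on the support
of $g$ by a Schwartz kernel. Hence
$|u(t,x_1)|^2\lesssim\int_{|x-x_1|\leq E}\mu\,dx+\negl$. At the points of this
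integral $U\gtrsim E^{-C}U_\flat(t,x_1)$, by the Harnack inequality with $x$ and $P$
rescaled by $E$. The left side of \eqref{inout} is therefore
$\gtrsim E^{-C}\int_{|t|,|x|\leq\rho}|u|^2U_\flat-\negl$.

On the right side of \eqref{inout}, the contribution of $f_\pi$ to the integral
defining $\mu$ is negligible outside ${\cal C}_\pi$. This follows from the Gaussian
decay in $P$ and integration by parts in $\xi$. The sets ${\cal C}_\pi$ have overlap
$O(E^C)$, so by Cauchy--Schwarz
\[ \mu\lesssim E^CK^{-3\ell/2}\sum_\pi\|f_\pi\|_2^2\,1_{{\cal C}_\pi}+\negl . \]
We have $|{\cal C}_\pi|\lesssim E^CK^{3+3\ell/2}$. Finally, a translation and a real
linear map take ${\cal C}_\pi$ to a fixed set, so the average of $U$ over it is
$\lesssim\inf_{{\cal C}_\pi}U$. \qed

\section{Proof of Proposition \ref{step}}\label{sec-step}

Let $\tilde w={\cal M}(w_\sharp)$ if $j\geq1$, and $\tilde w=w_\sharp$ if $j=0$. Put
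$w^+=(\tilde w^*)_\sharp$. The norm bound follows from \eqref{Mbound} and
Proposition \ref{weights}. By homogeneity we may assume that $\|\tilde w\|_\sharp=1$.
Fix a cap $\theta$ of level $i$, and let $T=T_i\leq R/K$.

\smallskip
{\it Step 1: strips.} Group the caps $\theta^+\subset\theta$ into strips
$\vartheta$ according to their $\omega''$-projections. Define $g$ as $I_\theta w$
was defined, but with $|x''|\leq K/2$. By \eqref{freq}, the functions
$x''\mapsto F_\vartheta(X+\L_\theta(0,0,x''))$ have spectra in finitely overlapping
balls of radius $O(K^{-1/2})$. They are thus essentially orthogonal against a
Schwartz weight at scale $K^{1/2}$. Also
$I_\theta w(X)\leq g(X+\L_\theta(0,0,x''))$ for $|x''|\leq K/2$. Therefore
\[ \int|F_\theta|^2(I_\theta w)^\gamma\lesssim\sum_\vartheta\int|F_\vartheta|^2g^\gamma+\negl . \]

{\it Step 2: reduction to a free solution.} Fix $\vartheta$, with center
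$\omega_0$. Let $H_1$ and $H_2$ be the $(\omega',\omega')$ and $(\omega'',\omega')$
blocks of $D^2\phi_0(\omega_0)$, so that $H_1>0$. Let $\L$ be the frame with
$v_0=\nabla\phi_0(\omega_0)$ and
\[ J(x',x'')=(H_1^{1/2}x',\ H_2H_1^{-1/2}x'+x''). \]
For a cap $\theta^+\subset\vartheta$ with center $\omega$, put
$b=T^{1/2}H_1^{1/2}(\omega'-\omega_0')$. Then
\begin{equation}\label{slope}
T^{1/2}J^{-1}(\nabla\phi_0(\omega)-v_0)=(b,0)+O(K^{-1/2}).
\end{equation}
Use \eqref{freq} and complete the square. After a fixed modulation, the function
$(t,x')\mapsto F_{\theta^+}(X_0+\L(t,x',0))$ has spectrum within $O(1/K)$ of
\[ \{(-|\xi|^2/2,\xi):\ |\xi-b|\lesssim K^{-1/2}\}. \]
Let $G_{\theta^+}(x')$ be its value at $t=0$, and let
$u_{X_0}=e^{it\Delta/2}\sum_{\theta^+\subset\vartheta}G_{\theta^+}$. Because the
spectrum has thickness $O(1/K)$, $F_\vartheta$ is reproduced by a Schwartz average
of such free solutions over initial times at scale $K$. So for $|x'|\leq\rho$,
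\[ |F_\vartheta(X)|^2\lesssim K^{-1}\int_{|t|\leq\rho}|u_{X-\L(t,x',0)}(t,x')|^2dt+\negl . \]
It is therefore enough to prove, for $|X_0|\leq R^2$, that
\begin{equation}\label{local}
\int_{|t|,|x'|\leq\rho}|u_{X_0}|^2g^\gamma\lesssim E^CK^\gamma\sum_{\theta^+\subset\vartheta}
\int_{|x'|\lesssim\rho}|G_{\theta^+}|^2(I_{\theta^+}w^+)^\gamma\,dx'+\negl ,
\end{equation}
and then integrate in $X_0$. Here the weights are evaluated at $X_0+\L(t,x',0)$,
with $t=0$ on the right. The region $|X|\geq R^2/2$ contributes negligibly.

\smallskip
{\it Step 3: packets.} Decompose each $G_{\theta^+}$ into packets $f_\pi$ with
$b_\pi=b$, by a band-limited partition of unity at scale $K^{1/2}$. Only those with
$|x_\pi|\lesssim\rho$ matter in \eqref{local}. Let $\lambda_\pi$ be the infimum of
$I_{\theta^+}w^+$ over $|x'-x_\pi|\leq EK^{1/2}$, $t=0$. Then
$R^{-3n}\leq\lambda_\pi\leq1$. Up to a negligible error,
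$\sum\lambda_\pi^\gamma\|f_\pi\|_2^2$ is bounded by a constant times the sum in
\eqref{local}. There are $O(\log R)$ dyadic classes
$\lambda\leq\lambda_\pi<2\lambda$. It suffices to show, for the free solution $u$
formed from one nonempty class, that
\begin{equation}\label{class}
\int_{|t|,|x'|\leq\rho}|u|^2g^\gamma\lesssim E^CK^\gamma\lambda^\gamma\sum_\pi\|f_\pi\|_2^2+\negl .
\end{equation}

We record two consequences of \eqref{slope} and Taylor's formula for $h$. First,
the plates occurring in the definition of $\lambda_\pi$ lie within $O(K^2)$ of
$X_0+\L(B_\pi)$, where
\[ B_\pi=\{|t|\leq K,\ |x'-x_\pi-tb_\pi|\leq2EK^{1/2},\ |x''|\leq CK^{3/2}\}. \]
Since $w^+=(\tilde w^*)_\sharp$, it follows that
\begin{equation}\label{small}
\inf_{X_0+\L(B_\pi)}\tilde w^*<2\lambda .
\end{equation}
Second, for $|t_1|,|x_1'|\leq\rho$ and a small constant $c$,
\begin{equation}\label{big}
\begin{split}
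&w_\sharp\geq g(t_1,x_1')\hbox{ on the }K^7\hbox{-neighbourhood of}\\
&X_0+\L(\{|t-t_1|\leq c,\ |x'-x_1'|\leq c,\ |x''|\leq cK\}).
\end{split}
\end{equation}
By Corollary \ref{dilate} with $r\approx\rho$, these imply that
$g(t_1,x_1')\lessapprox\rho\lambda$.

\smallskip
{\it Step 4: the weight $U$.} Let $V$ be given by Proposition \ref{weights} for
$\tilde w$, $\L$ and $X_0$, and let $A=E\lambda$. If $j\geq1$, take $U$ from Lemma
\ref{product}. If $j=0$, take $U=V/A$.

We claim that $\inf_{{\cal C}_\pi}U\leq1$ for each $\pi$ in the class. Otherwise
$V(q,q'')\geq A$ for $q\in{\cal C}_\pi$, $|x''|\leq r_0/2$ and $|P''|\leq1$.
Proposition \ref{weights}(c), with $\mu=(b_\pi,0)$, then gives
$\tilde w^*\gtrapprox E\lambda$ on $X_0+\L(B_\pi)$. For large $R$ this contradicts
\eqref{small}.

Now let $q$ satisfy $|t-t_1|,|x'-x_1'|\leq c/2$, $1\leq|\tau|\leq2$ and $|P'|\leq1$.
Suppose that $j\geq1$. The frame $\L$ maps the $x''$-directions into the subspace
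that defines ${\cal M}$. Hence \eqref{big}, \eqref{Mdecay} and Proposition
\ref{weights}(b), with the average restricted to $|\zeta|\leq c/2$, give
\[ V(q,q'')\gtrapprox g(t_1,x_1')\min\big(1,(K/|q''|)^\sigma\big),\qquad|q''|\leq2r_0 . \]
Since $g(t_1,x_1')\lessapprox KA$, Lemma \ref{product}(ii) applies with
$Y=g(t_1,x_1')/E$. We obtain
\[ g(t_1,x_1')^\gamma\lesssim E^CK^{\gamma-1}\lambda^\gamma(1+U(q)). \]
If $j=0$, then $\gamma=1$, and the same inequality follows directly from \eqref{big}
and Proposition \ref{weights}(b). Averaging in $q$ gives
$g^\gamma\lesssim E^CK^{\gamma-1}\lambda^\gamma(1+U)_\flat$. Lemma \ref{gauss},
applied to $1+U$, now yields \eqref{class}. \qed

\section{Proof of Theorem \ref{thm2}}

By duality we may take $p\leq2$, so that $1/p=1/2+s$. For a multiplier supported in
a fixed ball, the $L^p$ norm of the kernel is at most a constant times the operator
norm. By Khintchine's inequality, some choice of signs in $\sum\pm M_a$ therefore
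has operator norm
\begin{equation}\label{khin}
\gtrsim\Big\|\Big(\sum_a|\check M_a|^2\Big)^{1/2}\Big\|_p .
\end{equation}
We take each $M_a$ to be a nonnegative bump function adapted to a small fixed dilate
of $\Pi_a$.

First let $S$ be arbitrary, and use $\approx\d^{-m/2}$ sectors with
$\d^{1/2}$-separated normals. Then $|\check M_a|\gtrsim\d^{1+m/2}$ on a plate of
volume $\approx\d^{-1-m/2}$ centered at $0$. The outer halves of these plates have
finite overlap. So \eqref{khin} is
$\gtrsim\d^{1+\frac m2-\frac{m+1}p}=\d^{-(m+1)s+\frac12}$. The operator norm is also
$\gtrsim1$, and this proves (i).

For the other cases, write $\xi=(\xi^1,\xi^2,\xi^3)\in\R^j\times\R^j\times\R^{\ell-j}$.
Consider the graphs, near the origin, of
\begin{align*}
\phi&=\frac{\xi^1\cdot\xi^2+|\xi^3|^2}{1+\eta}&&(k=1\leq j),\\
\phi&=\sum_{i\leq k}\frac{\xi^1_i\xi^2_i}{1+\eta_i}+\sum_{k<i\leq j}\xi^1_i\xi^2_i+|\xi^3|^2&&(0\leq k\leq j).
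\end{align*}
Both have type $(\ell,j,k)$. Near any of its nonzero points, a cone as in (iii) with
$j\geq1$ is affinely equivalent to the first graph. Likewise a hyperbolic
paraboloid is equivalent to the second, with $k=0$.

Each graph contains a piece of the $\nu$-dimensional plane on which $\xi^1$, $\xi^3$
and the first coordinate vanish. The rulings in this plane are
$\xi^2=a+\Lambda_a\eta$. Here $\Lambda_a\eta=\eta a$ in the first case, and
$\Lambda_a\eta=(a_1\eta_1,\dots,a_k\eta_k,0,\dots,0)$ in the second. We use the
sectors along the rulings with $a\in\d^{1/2}{\mathbb Z}^j$, $|a|\leq c$.

Restricting a continuous multiplier to a subspace does not increase its norm
\cite{dL}. We may thus apply \eqref{khin} in $\R^\nu$, with dual variables
$(x,y)\in\R^j\times\R^k$. The kernel of the restriction of $M_a$ has size
$\gtrsim\d^{j/2}$ on the set
\[ |x|\leq c\d^{-1/2},\qquad|y+\Lambda_a^Tx|\leq c . \]
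Let $c_2\ll c_1\ll c$. Suppose that $c_1\leq\d^{1/2}x_i\leq2c_1$ for all $i$, and
that $|y|\leq c_2\d^{-1/2}$. Then $(x,y)$ belongs to $\gtrsim\d^{-(j-k)/2}$ of these
sets. Hence the square function is $\gtrsim\d^{\nu/4}$ on a set of measure
$\approx\d^{-\nu/2}$, and \eqref{khin} is
$\gtrsim\d^{\frac\nu4-\frac\nu{2p}}=\d^{-\nu s/2}$. \qed

\begin{thebibliography}{99}

\bibitem{Al} S. Alesker, Quaternionic Monge--Amp\`ere equations, J. Geom. Anal. 13 (2003).

\bibitem{BHR} F. Ballesta-Yag\"ue, J. Hickman, H. Roy, Oscillatory integral operators of
arbitrary signature: beyond the universal estimates, arXiv:2611.26265.

\bibitem{BD1} J. Bourgain, C. Demeter, The proof of the $l^2$ decoupling conjecture,
Ann. of Math. 182 (2015).

\bibitem{BD2} J. Bourgain, C. Demeter, Decouplings for curves and hypersurfaces with
nonzero Gaussian curvature, J. Anal. Math. 133 (2017).

\bibitem{DW} C. Demeter, S. Wu, Restriction and decoupling estimates for the hyperbolic
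paraboloid in $\R^3$, preprint, 2025.

\bibitem{GO} S. Guo, C. Oh, Remarks on Wolff's inequality for hypersurfaces,
Math. Proc. Cambridge Philos. Soc. 168 (2020).

\bibitem{GWZ} L. Guth, H. Wang, R. Zhang, A sharp square function estimate for the cone in
$\R^3$, Ann. of Math. 192 (2020).

\bibitem{HI} J. Hickman, M. Iliopoulou, Sharp $L^p$ estimates for oscillatory integral
operators of arbitrary signature, Math. Z. 301 (2022).

\bibitem{Ki} C. O. Kiselman, The partial Legendre transformation for plurisubharmonic
functions, Invent. Math. 49 (1978).

\bibitem{LP} I. {\L}aba, M. Pramanik, Wolff's inequality for hypersurfaces, arXiv preprint,
2004.

\bibitem{LW} I. {\L}aba, T. Wolff, A local smoothing estimate in higher dimensions,
J. Anal. Math. 88 (2002).

\bibitem{dL} K. de Leeuw, On $L_p$ multipliers, Ann. of Math. 81 (1965).

\bibitem{OA} OpenAI, Local smoothing for the Euclidean wave equation, manuscript,
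October 25, 2026.

\bibitem{PS} M. Pramanik, A. Seeger, $L^p$ regularity of averages over curves and bounds
for associated maximal operators, Amer. J. Math. 129 (2007).

\bibitem{Ta} T. Tao, The Bochner--Riesz conjecture implies the restriction conjecture,
Duke Math. J. 96 (1999).

\bibitem{Te} F. Temur, The square function estimates for cones in arbitrary dimensions and
elliptic quadrics, arXiv:2611.07085.

\bibitem{WZ} D. Wan, W. Zhang, Quasicontinuity and maximality of quaternionic
plurisubharmonic functions, J. Math. Anal. Appl. 424 (2015).

\bibitem{Wa} X. Wang, OpenAI's proof of the local smoothing conjecture: a harmonic
analytic perspective, arXiv:2611.30274.

\bibitem{Wo} T. Wolff, Local smoothing type estimates on $L^p$ for large $p$,
Geom. Funct. Anal. 10 (2000).

\bibitem{Zh} J. Zhu, Dirichlet problem of quaternionic Monge--Amp\`ere equations,
J. Differential Equations 262 (2017).

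\end{thebibliography}

\end{document}
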